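\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,hmarginratio=1:1]{geometry}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conj}{Hecke Orbit Conjecture}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\makeatletter
\let\c@equation\c@theorem
\makeatother
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
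\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Fil}{Fil}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\breve{\mathbb{Q}}_p}
\newcommand{\Acr}{\mathbb{A}_{\mathrm{cris}}}
\newcommand{\Bcr}{\mathbb{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sX}{\mathsf{X}}

\title{On the Hecke orbit conjecture beyond abelian type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We establish the continuous part of the Hecke orbit conjecture of Chai and Oort for every Shimura variety, at all but finitely many primes. This includes the exceptional Shimura varieties, which have no description in terms of abelian varieties. The proof attaches to a subvariety of a central leaf a descent cocycle with values in the Tate module of a $p$-divisible group. We show that Hecke symmetry forces the image of this cocycle to be a subgroup scheme, and that monodromy forces the subgroup to be open. As a by-product, central leaves are smooth of the expected dimension. For $\mu$-ordinary points we obtain the whole conjecture: their prime-to-$p$ Hecke orbits are Zariski dense in the special fiber.
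\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A celebrated theorem of Chai~\cite{Cha95} says that the prime-to-$p$ Hecke orbit of an ordinary principally polarized abelian variety in characteristic $p$ is Zariski dense in the moduli space $\mathcal{A}_g$. For other abelian varieties this cannot hold, because isogenies of degree prime to $p$ do not change the $p$-divisible group. The orbit is therefore confined to a central leaf in the sense of Oort~\cite{Oor04}, and Chai and Oort predicted that there is no further constraint. This paper deals with their prediction for arbitrary Shimura varieties, where abelian varieties are no longer available and only their $\ell$-adic and crystalline realizations remain.

To fix the setting, let $(\sG,\sX)$ be a Shimura datum, let $\sK=\prod_v\sK_v\subseteq\sG(\mathbb{A}_f)$ be a neat compact open subgroup, and put $G=\sG^{\mathrm{ad}}$. By the work of Bakker--Shankar--Tsimerman~\cite{BST} and Madapusi--Youcis~\cite{MY}, the associated Shimura variety has an integral canonical model at the places above all sufficiently large primes $p$. Its special fiber $S$ over $k=\overline{\mathbb{F}}_p$ carries prime-to-$p$ Hecke correspondences and an $F$-crystal $\cM$ with $G$-structure. The \emph{central leaf} $C(x)$ of a point $x\in S(k)$ is the locus where $\cM$ is geometrically isomorphic to $\cM_x$. The following statement was proposed by Oort for $\mathcal{A}_g$ \cite[Conjecture 6.2]{Oor04} and by Chai for PEL type \cite[Conjecture 3.2]{Cha06}; the models just mentioned give it a meaning in general.

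\begin{conj}
For every $x\in S(k)$, the prime-to-$p$ Hecke orbit of $x$ is Zariski dense in $C(x)$.
\end{conj}

It is customary to split the conjecture in two. The \emph{continuous part} asserts that the closure of the orbit is equidimensional of dimension $\dim C(x)$, and the \emph{discrete part} that the orbit meets every component of $C(x)$. The Siegel case is due to Chai and Oort; see \cite{CO11} and the account in \cite{DvH}. For Hodge type, after partial results including \cite{Xia,MST,vH}, the continuous part was proved at odd primes of good reduction by D'Addezio and van Hoften~\cite{DvH}. The discrete part in that case is a theorem of Kret and Shin~\cite{KS}; see also \cite{vHX}. These results do not reach the data of types $E_6$, $E_7$, and mixed type $D$, for which, to our knowledge, the conjecture was open even at ordinary points.

Write $\nu_x$ for the dominant Newton cocharacter of $\cM_x$ and $2\rho$ for the sum of the positive roots of $G$. We prove:

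\begin{thma}[Theorem~\ref{thm:main}]
For every $(\sG,\sX,\sK)$ and all but finitely many $p$, the continuous part of the Hecke Orbit Conjecture holds. More precisely, let $x\in S(k)$, and let $\ell\neq p$ be a prime such that $G_{\Q_\ell}$ has no anisotropic simple factor. Then $C(x)$ is smooth of pure dimension $\langle2\rho,\nu_x\rangle$, and the closure in $C(x)$ of the $\ell$-power Hecke orbit of $x$ is a union of connected components of $C(x)$.
\end{thma}

The condition on $\ell$ holds for almost all primes. For the open leaf the discrete part is easy, and we obtain Chai's theorem for all Shimura varieties:

\begin{thmb}[Corollary~\ref{cor:ordinary}]
For every $(\sG,\sX,\sK)$ and all but finitely many $p$, the prime-to-$p$ Hecke orbit of any $\mu$-ordinary point of $S(k)$ is Zariski dense in $S$.
\end{thmb}

We do not prove the discrete part for the remaining leaves. The excluded primes are not explicit. They come only from the facts about integral models collected in Theorem~\ref{thm:input}, for which we rely on the recent papers \cite{BST,MY,KP,HKKP}.

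\subsection*{Crystals with many symmetries}

Theorem A is deduced from a statement that does not mention Shimura varieties. Let $K$ be a separable closure of the function field of an $m$-dimensional variety over $k$. Let $\cM$ be an $F$-crystal with $G$-structure over $K$ that becomes constant over $\overline{K}$, and whose adjoint isocrystal has slopes in $[-1,1]$. Its Newton cocharacter $\nu$ determines a unipotent subgroup $U$ of $G$, which contains the monodromy group of $\cM$.

\begin{thmc}[Theorem~\ref{thm:bounds}]
In this situation:
\begin{enumerate}
\item If the Kodaira--Spencer map of $\cM$ is injective, then $m\le\langle2\rho,\nu\rangle$.
\item If the monodromy group of $\cM$ is $U$, and the automorphisms $\gamma$ of $K/k$ with $\gamma^*\cM\cong\cM$ have fixed field $k$, then $m\ge\langle2\rho,\nu\rangle$.
\end{enumerate}
\end{thmc}

Here is the idea behind the lower bound. The crystal is described by a descent cocycle over the ring $\overline{K}\otimes_K\overline{K}$. Its logarithm is a point of the Tate module of a $p$-divisible group $X$ of dimension $\langle2\rho,\nu\rangle$. The symmetries of $\cM$ move this point only through a compact group, so each of its coordinates has a finite orbit. Since the fixed field is $k$, all $\overline{K}$-linear relations among the coordinates are defined over $k$, and the cocycle identity then says that the image of the point is a subgroup scheme. This is the mechanism that produces the Galois group in Takeuchi's treatment of Picard--Vessiot theory~\cite{Tak89}. The monodromy hypothesis makes the subgroup open. One of its finite quotients yields a purely inseparable extension of $K$ requiring at least $\dim X$ generators, whereas $m$ generators always suffice.

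\subsection*{Comparison with the Hodge type case}

The plan of playing the monodromy of an orbit closure against a linear structure on it is due to Chai and Oort, and was carried out in \cite{vH,DvH}. We take several ingredients from this circle of ideas: Chai's $\ell$-adic monodromy argument~\cite{Cha05}, the parabolicity theorem~\cite{DA23} with its refinement in \cite{DvH}, and the unipotent groups built from Tate modules in \cite{CS17,Kim,DvH}.

The difference lies in the origin of the linear structure. In \cite{DvH} it comes from the Chai--Oort rigidity theorem, applied to the action of the automorphisms of an abelian variety over $k$ on the formal neighborhood of the leaf. We work at the generic point of the orbit closure instead. Consequently, we need neither stabilizers of closed points, nor the rigidity theorem, nor any prior knowledge of the local structure of leaves.

\section{Recollections on crystals and their monodromy}\label{sec:recollections}

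Throughout, $k=\overline{\mathbb{F}}_p$ and $\Qb=W(k)[1/p]$, with Frobenius $\sigma$. In this section and the next, $p$ is any prime and $G$ is a reductive group over $\Z_p$ with Lie algebra $\fg$.

\begin{definition}
An \emph{$F$-crystal with $G$-structure} $\cM$ on a scheme of characteristic $p$ is an exact tensor functor $V\mapsto\cM(V)$ from representations of $G$ on finite free $\Z_p$-modules to finite locally free crystals $M$ equipped with an isomorphism $\varphi\colon F^*M[1/p]\to M[1/p]$. For $b\in G(\Qb)$, we write $\cM_b$ for the one over $k$ given by $V\mapsto(V\otimes W(k),b\sigma)$.
\end{definition}

Over a perfect field, the Hodge filtration of an $F$-crystal $M$ is
\begin{equation}\label{eq:hodge}
\Fil^i(M/pM)=\text{the image of }\{v\in M\mid\varphi(v)\in p^iM\}.
\end{equation}

Given $b$, let $\fu$ be the part of negative slope of the isocrystal $(\fg\otimes\Qb,\Ad(b)\sigma)$. It is the Lie algebra of a unipotent subgroup $U\subseteq G_{\Qb}$, namely the unipotent radical of the stabilizer of the ascending slope filtration. In any faithful representation, $U$ consists of those $g\in G$ for which $g-1$ strictly lowers slopes. We put
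\[
d(b)=-(\text{the sum of the slopes of $\fu$, with multiplicities})=\langle2\rho,\nu_b\rangle .
\]

A $k$-algebra $R$ is \emph{regular semiperfect} if it is the quotient of a perfect ring by a finite regular sequence. Such a ring has a universal $p$-complete divided power thickening $\Acr(R)$, which is $p$-torsion free \cite[Section 8]{BMS19}. Its description as a completed divided power envelope shows that $\Acr(R\otimes_kR')=\Acr(R)\widehat{\otimes}_{W(k)}\Acr(R')$. We abbreviate $\Bcr(R)=\Acr(R)[1/p]$.

Let $N$ be an isocrystal over $k$ with slopes in $[-1,0)$. We normalize covariant Dieudonn\'e theory as in \cite{CS17}. Thus a \emph{Dieudonn\'e lattice}, that is, a lattice $\Lambda\subseteq N$ with $\Lambda\subseteq\varphi\Lambda\subseteq p^{-1}\Lambda$, corresponds to a connected $p$-divisible group $X$, whose dimension $d$ is minus the sum of the slopes of $N$. Its Tate module $T_pX=\lim X[p^r]$ is an affine group scheme. The ring $\cO(T_pX)$ is regular semiperfect: if $X=\Spf k[\![z_1,\dots,z_d]\!]$, it is the quotient by $(z_1,\dots,z_d)$ of the colimit of $\cO(X)$ along $[p]^*$, and this colimit is perfect and flat over $\cO(X)$. The universal cover $\widetilde{X}$ is the functor $R\mapsto T_pX(R)[1/p]$ on $k$-algebras; it depends only on $N$. The next result is contained in \cite[Theorem A and Proposition 3.1.3]{SW13}.

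\begin{theorem}[Scholze--Weinstein]\label{thm:sw}
For regular semiperfect $R$, there is an isomorphism $\widetilde{X}(R)\cong(N\otimes_{\Qb}\Bcr(R))^{\varphi=1}$, natural in $R$ and $N$. Moreover, $\widetilde{X}\cong\Spf k[\![x_1^{1/p^\infty},\dots,x_d^{1/p^\infty}]\!]$.
\end{theorem}

A surjection of isocrystals $\lambda\colon N\to N'$ induces a faithfully flat map $T_pX\to T_pX'$, where $X'$ corresponds to $\lambda(\Lambda)$. We say that $\lambda$ \emph{kills} a subscheme of $T_pX$ if this map vanishes on it, and we call a subscheme of $T_pX$ \emph{open} if it contains $p^aT_pX$ for some $a\ge0$. The latter term will only be applied to closed subgroup schemes, by analogy with profinite groups.

\begin{lemma}\label{lem:commutative}
A closed subgroup scheme $H\subseteq T_pX$ is open or is killed by a surjection onto a non-zero isocrystal.
\end{lemma}
\begin{proof}
We have $H=\lim H_r$, where $H_r$ is the image of $H$ in $X[p^r]$. The Dieudonn\'e modules of the $H_r$ are submodules of $\Lambda/p^r\Lambda$ with surjective transition maps. They are therefore the images of a single Dieudonn\'e submodule $\Lambda'\subseteq\Lambda$. If $\Lambda'\supseteq p^a\Lambda$ for some $a$, then $H\supseteq p^aT_pX$. Otherwise $N/\Lambda'[1/p]$ is non-zero, and the projection onto it kills $H$.
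\end{proof}

We turn to monodromy. By the monodromy group of an $F$-isocrystal, overconvergent or not, we mean the Tannaka group of the underlying isocrystal. The first result combines the theory of weights \cite{Del80,AC18} with the independence theorem of \cite{DA20}.

\begin{theorem}[Deligne, Abe--Caro, D'Addezio]\label{thm:independence}
On a smooth geometrically connected variety over a finite field, consider a pure lisse $\ell$-adic sheaf and an overconvergent $F$-isocrystal with the same rational Frobenius polynomials at all closed points. Then the geometric monodromy group of the former and the monodromy group of the latter have semisimple identity components of equal dimension.
\end{theorem}

In the second result, the first assertion is the main theorem of \cite{DA23}. The other one is established in \cite[Section 3]{DvH} as the principal step towards Theorem II of that paper; see also the summary in \cite[Section 1.3]{DvH}.

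\begin{theorem}[D'Addezio, D'Addezio--van Hoften]\label{thm:parabolicity}
Let $\mathcal{N}^\dagger$ be a semisimple overconvergent $F$-isocrystal with constant Newton polygon on a smooth connected variety $Y$ over $k$, and let $\mathcal{N}$ be the underlying $F$-isocrystal. The monodromy group of $\mathcal{N}$ is the stabilizer $P$ of the slope filtration in the monodromy group of $\mathcal{N}^\dagger$. The monodromy group of the restriction of $\mathcal{N}$ to a separable closure of $k(Y)$ is the unipotent radical of $P$.
\end{theorem}

Semisimplicity may be checked here on the underlying overconvergent isocrystal. Indeed, $\varphi-1$ is surjective on every isocrystal over $k$, so a splitting can always be corrected to commute with Frobenius.

\section{Descent cocycles and dimension bounds}\label{sec:bounds}

Fix $b\in G(\Qb)$ such that the slopes of $\fu$ lie in $[-1,0)$, and put $d=d(b)$. Let $K$ be a separable closure of a finitely generated extension of $k$ of transcendence degree $m$. Its perfection $L$ is algebraically closed. Let $\cM$ be an $F$-crystal with $G$-structure over $K$, and assume given an isomorphism $\alpha\colon\cM_{b,L}\to\cM_L$.

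\begin{definition}\label{def:conditions}
We say that $\cM$
\begin{enumerate}
\item is \emph{immersive} if the filtration \eqref{eq:hodge} over $L$ descends to the $K$-vector space with connection $M$ underlying $\cM(\fg)$, and the Kodaira--Spencer map $\Der_k(K)\to\bigoplus_i\Hom(\Fil^iM,M/\Fil^iM)$ is injective;
\item has \emph{full monodromy} if $\dim_{\Qb}H^0_{\mathrm{cris}}(K,\cM(V))[1/p]=\dim_{\Qb}(V\otimes\Qb)^U$ for every representation $V$;
\item is \emph{homogeneous} if the automorphisms $\gamma$ of $K/k$ with $\gamma^*\cM\cong\cM$ have fixed field $k$.
\end{enumerate}
\end{definition}

This section is devoted to the following result.

\begin{theorem}\label{thm:bounds}
If $\cM$ is immersive, then $m\le d$. If $\cM$ is homogeneous and has full monodromy, then $m\ge d$.
\end{theorem}

\subsection{The cocycle}

Put $A=L\otimes_KL$ and choose a $p$-basis $t_1,\dots,t_m$ of $K$. Then
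\[
A\cong L[y_1^{1/p^\infty},\dots,y_m^{1/p^\infty}]/(y_1,\dots,y_m),\qquad y_j^{1/p^n}=1\otimes t_j^{1/p^n}-t_j^{1/p^n}\otimes1 .
\]
In particular $A$ is regular semiperfect, and so is $L\otimes_KL\otimes_KL$. Since $\cM$ is defined over $K$, we can form
\[
u=(\mathrm{pr}_1^*\alpha)^{-1}\circ\mathrm{pr}_2^*\alpha\in G(\Acr(A)).
\]
This element commutes with the Frobenius of $\cM_b$, restricts to $1$ along the diagonal $A\to L$, and satisfies $u_{13}=u_{12}u_{23}$ over $L\otimes_KL\otimes_KL$.

\begin{lemma}\label{lem:cocycle}
We have $u\in U(\Bcr(A))$. If $V$ is a representation and $w\in V\otimes\Qb$ is fixed by $u$, then $\alpha(w)$ comes from $H^0_{\mathrm{cris}}(K,\cM(V))[1/p]$.
\end{lemma}
\begin{proof}
The kernel $I$ of $\Acr(A)\to W(L)$ is the $p$-completed $W(L)$-span of the elements $e_a=\prod_j[y_j^{a_j}]/\lfloor a_j\rfloor!$ for $0\neq a\in\Z[1/p]_{\ge0}^m$. We have $\varphi^n(e_a)=e_{p^na}\prod_j\lfloor p^na_j\rfloor!/\lfloor a_j\rfloor!$, so $\varphi^n$ tends pointwise to zero on $I$. An isocrystal $N$ with non-negative slopes has a $\varphi$-stable lattice, and therefore $(N\otimes I)^{\varphi=1}=0$. If $V$ is faithful, then $u-1$ is a $\varphi$-invariant element of $\End(V\otimes\Qb)\otimes I$. It must lie in the part of negative slope, which gives the first claim.

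The second claim is descent for sections of crystals along $K\to L$; compare \cite{Dri}. Explicitly, let $\cO$ be a Cohen ring of $K$, mapped to $W(L)$ by sending lifts of the $t_j$ to $[t_j]$. We may assume that $w$ is integral. The two pullbacks of $\alpha(w)$ agree over $\Acr(A)$, hence over the thickening $W(L)\widehat{\otimes}_{\cO}W(L)$ of $A$. Flat descent modulo each $p^n$ gives $\alpha(w)\in\cM(V)(\cO)$. This section is horizontal, because the completed divided power envelope of the diagonal of $\cO$ injects into $\Acr(A)$.
\end{proof}

Let $\widetilde{X}$ be the universal cover attached to the isocrystal $\fu$. By the lemma and Theorem~\ref{thm:sw}, we obtain a point
\[
\xi=\log u\in(\fu\otimes\Bcr(A))^{\varphi=1}=\widetilde{X}(A).
\]

\subsection{The upper bound}

Let $R$ be the completion of $L[y_1^{1/p^\infty},\dots,y_m^{1/p^\infty}]$ along $\fa=(y_1,\dots,y_m)$. This is a perfect local ring, which identifies with the inverse limit of $A$ along Frobenius. In the coordinates of Theorem~\ref{thm:sw}, the point $\xi$ is thus given by $d$ elements $x_1,\dots,x_d$ of the maximal ideal of $R$.

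\begin{lemma}\label{lem:primary}
If $\cM$ is immersive, then the ideal $(x_1,\dots,x_d)\subseteq R$ contains a power of $\fa$.
\end{lemma}
\begin{proof}
Otherwise, some prime $\mathfrak{p}\subseteq R$ contains all the $x_i$ but not $\fa$. Choose a valuation ring $O$ of the fraction field of $R/\mathfrak{p}$ that dominates $R/\mathfrak{p}$. It is perfect, and $\fa O$ is generated by the image $\varpi$ of one of the $y_j$, which is a non-zero non-unit. Hence $O/\varpi$ is regular semiperfect. All the $x_i^{1/p^n}$ lie in $\mathfrak{p}$, so the map $A\to O/\varpi$ sends $\xi$ to $0$. As $\Acr(O/\varpi)$ is $p$-torsion free, it sends $u$ to $1\in G(\Acr(O/\varpi))$.

The two inclusions $L\to A$ lift to $R$, and so give maps $i_1,i_2\colon L\to O$ with $i_2(t_j)-i_1(t_j)=y_j$. They agree on $K$ modulo $\varpi$. Therefore
\[
\partial=i_2-i_1\colon K\to\varpi O/\varpi^2O
\]
is a non-zero $k$-derivation. Give the square-zero thickening $O/\varpi^2\to O/\varpi$ the trivial divided powers. The crystal $\cM(\fg)$ provides an isomorphism $\varepsilon\colon i_2^*M\to i_1^*M$ over $O/\varpi^2$, which is $v\mapsto v+\nabla_\partial(v)$ by Taylor's formula. In the frames given by $\alpha$, the map $\varepsilon$ is the image of $\Ad(u)$, and thus is the identity. In the same frames the Hodge filtration is defined over $k$, by \eqref{eq:hodge}. So $\varepsilon$ preserves the Hodge filtration. This says that $\partial$ is annihilated by the Kodaira--Spencer map tensored with the $K$-vector space $\varpi O/\varpi^2O$, a contradiction.
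\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:bounds}]
Suppose that $\fa^eR\subseteq(x_1,\dots,x_d)$. Choose $x_i'$ in the uncompleted ring $L[y^{1/p^\infty}]$ with $x_i'\equiv x_i$ modulo $\fa^{e+1}R$. Then $\fa^e\subseteq(x_1',\dots,x_d')+\fa^{e+1}$ in $L[y^{1/p^\infty}]$. This inclusion involves only finitely many elements, so it holds in $L[y_1^{1/p^n},\dots,y_m^{1/p^n}]$ for some $n$. By Nakayama's lemma, the $x_i'$ generate an ideal primary to the maximal ideal in the local ring at the origin. That ring is Noetherian of dimension $m$, and Krull's theorem gives $m\le d$.
\end{proof}

\subsection{Open subgroups of unipotent Tate modules}

By Theorem~\ref{thm:sw}, the bracket of $\fu$ makes $\widetilde{X}(R)$ a nilpotent Lie algebra over $\Q_p$ for every regular semiperfect $R$. Finite products of Tate modules are spectra of such rings. We may therefore define morphisms between these products, and verify identities among them, by evaluating on universal points. Fix $c$ such that $p^c$ clears the denominators of the Baker--Campbell--Hausdorff formula for $\fu$.

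\begin{lemma}\label{lem:lattice}
There is a Dieudonn\'e lattice $\Lambda\subseteq\fu$ whose Tate module $T=T_pX$ satisfies $[T,T]\subseteq p^cT$ and $\xi\in T(A)$.
\end{lemma}
\begin{proof}
Start with a Dieudonn\'e lattice $\Lambda_0$ that is a direct sum of isoclinic ones. The bracket of the two universal points over $T_0\times T_0$ lies in $p^{-e}T_0$ for some $e$, so $\Lambda_1=p^{c+e}\Lambda_0$ has the first property. Let $s$ be a common denominator of the slopes, and let $\theta$ act on the part of slope $q$ of $\fu$ by $p^{sq}$. Then $\theta$ respects $\varphi$ and the bracket, so each $\theta^n\Lambda_1$ has the first property. Since $\theta^n\Lambda_1\supseteq p^{-n}\Lambda_1$, the second holds for large $n$.
\end{proof}

Fix such a lattice. The Baker--Campbell--Hausdorff formula is a $\Z_p$-linear combination of iterates of the biadditive morphism $p^{-c}[-,-]\colon T\times T\to T$. It thus defines a group law $*$ on $T$, which descends to each $X[p^r]=T/p^rT$. The $n$-th power of a point $t$ for this law is $nt$, and the cocycle identity becomes
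\begin{equation}\label{eq:cocycle}
\xi_{13}=\xi_{12}*\xi_{23}.
\end{equation}

\begin{proposition}\label{prop:open}
A closed subgroup scheme $H\subseteq(T,*)$ is open or is killed by a surjection of isocrystals $\lambda\colon\fu\to\fq\neq0$ that vanishes on $[\fu,\fu]$.
\end{proposition}
\begin{proof}
Assume that no such $\lambda$ exists. We argue by induction on the nilpotency class of $\fu$, the abelian case being Lemma~\ref{lem:commutative}. Let $\fz$ be the last non-zero term of the lower central series and $\fw$ the one before it, so that $[\fu,\fw]=\fz$. Write $T_\fz\subseteq T_\fw\subseteq T$ for the Tate modules attached to $\Lambda\cap\fz$ and $\Lambda\cap\fw$. By induction, the image of $H$ in $T/T_\fz$ contains $p^a(T/T_\fz)$ for some $a$.

The group $H$ is faithfully flat over this image. Given points $s$ of $T$ and $t$ of $T_\fw$, there are hence, fpqc locally, points $z,z'$ of $T_\fz$ such that $p^as+z$ and $p^at+z'$ lie in $H$. Their group commutator is $p^{2a}[s,t]$, which therefore lies in $H\cap T_\fz$.

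We claim that $H\cap T_\fz$ is open in $T_\fz$. If not, Lemma~\ref{lem:commutative} provides a surjection $\lambda'\colon\fz\to\fq'\neq0$ that kills it. The non-zero bilinear map $\beta=\lambda'\circ[-,-]\colon\fu\times\fw\to\fq'$ then vanishes on the pair of universal points
\[
s\in\fu\otimes\Bcr(\cO(T)),\qquad t\in\fw\otimes\Bcr(\cO(T_\fw)).
\]
Let $\fv\subseteq\fu$ be the smallest subspace with $s\in\fv\otimes\Bcr(\cO(T))$. It is $\varphi$-stable because $\varphi(s)=s$, and $\fu\to\fu/\fv$ kills all of $T$. Thus $\fv=\fu$, which means that the coordinates $s_i$ of $s$ in a basis $(e_i)$ of $\fu$ are linearly independent over $\Qb$. The same holds for the coordinates $t_j$ of $t$ in a basis $(f_j)$ of $\fw$. The tensor product of two torsion free $p$-complete $W(k)$-modules injects into its completion, so the products $s_it_j\in\Bcr(\cO(T\times T_\fw))$ are linearly independent. Now $\sum\beta(e_i,f_j)\otimes s_it_j=0$ forces $\beta=0$. This contradiction proves the claim.

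Say $H\supseteq p^{a'}T_\fz$. For $s$ and $z$ as in the second paragraph, $H$ contains the $p^{a'}$-th power $p^{a+a'}s+p^{a'}z$ of $p^as+z$, as well as the central point $p^{a'}z$. Hence it contains $p^{a+a'}s$, and $H$ is open.
\end{proof}

\subsection{The lower bound}

Let $\xi_r\in X[p^r](A)$ be the reduction of $\xi$, and let $B_r\subseteq A$ be the image of $\xi_r^*\colon\cO(X[p^r])\to A$. Thus $H_r=\Spec B_r$ is the scheme-theoretic image of $\xi_r$. Homogeneity enters only through the next statement.

\begin{proposition}\label{prop:subgroup}
Assume that $\cM$ is homogeneous. Then $L\otimes_kB_r\to A$ is injective for either of the two $L$-algebra structures on $A$, and $H_r$ is a subgroup scheme of $(X[p^r],*)$.
\end{proposition}
\begin{proof}
Let $\Gamma$ be the group of pairs $(\gamma,\iota)$, where $\gamma$ is an automorphism of $K/k$ and $\iota\colon\gamma^*\cM\to\cM$ is an isomorphism. It acts on $L$, and diagonally on $A$. Since $L/K$ is purely inseparable, we have $L^\Gamma=k$.

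Define $j=j(\gamma,\iota)$ by $\iota\circ\gamma^*\alpha=\alpha\circ j$. This is an automorphism of $\cM_{b,L}$. Morphisms of isocrystals do not change under extension of algebraically closed fields, so $j$ lies in the compact group
\[
J=\{g\in G(W(k))\mid gb=b\sigma(g)\},
\]
and it depends multiplicatively on $(\gamma,\iota)$. From the definition of $u$ we get $(\gamma\otimes\gamma)(u)=j^{-1}uj$, and hence $(\gamma\otimes\gamma)(\xi)=\Ad(j)^{-1}\xi$. The elements of $J$ that preserve $\Lambda$ and act trivially on $\Lambda/p^r\Lambda$ form an open subgroup, so its preimage $\Gamma_r\subseteq\Gamma$ has finite index. The group $\Gamma_r$ fixes $\xi_r$, and therefore fixes $B_r$ pointwise. Moreover, $L^{\Gamma_r}$ is algebraic over $L^\Gamma=k$, so it equals $k$.

Suppose now that $\sum_il_ia_i=0$ is a shortest non-trivial $L$-linear relation among $k$-linearly independent elements $a_i\in B_r$, scaled so that $l_1=1$. Applying an element of $\Gamma_r$ and subtracting gives a shorter relation, which must be trivial. Thus all $l_i$ lie in $L^{\Gamma_r}=k$, which is absurd. This proves the injectivity.

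Tensoring the two injections over $L$, we find that
\[
B_r\otimes_kB_r\to A\otimes_LA=L\otimes_KL\otimes_KL
\]
is injective. In other words, $(\xi_{r,12},\xi_{r,23})$ has scheme-theoretic image $H_r\times H_r$. By \eqref{eq:cocycle}, its composite with the group law is $\xi_{r,13}$, which factors through $H_r$. So $H_r$ is a non-empty closed subscheme of a finite group scheme that is stable under multiplication, and is hence a subgroup scheme.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:bounds}]
By Proposition~\ref{prop:subgroup}, the limit $H=\lim H_r$ is a closed subgroup scheme of $(T,*)$. It contains $\xi$ and has image $H_r$ in $X[p^r]$.

We first show that $H$ is open. If not, take $\lambda$ as in Proposition~\ref{prop:open}. Its kernel is the Lie algebra of a proper subgroup $U'\subsetneq U$, and $\lambda(\xi)=0$ gives $u\in U'(\Bcr(A))$. Since $U'$ is unipotent, $G_{\Qb}/U'$ is quasi-affine, so some regular function on $G_{\Qb}$ is invariant under $U'$ but not under $U$. Hence there is a representation $V$ with $(V\otimes\Qb)^{U'}\supsetneq(V\otimes\Qb)^U$. By Lemma~\ref{lem:cocycle}, the larger space embeds in $H^0_{\mathrm{cris}}(K,\cM(V))[1/p]$. This contradicts full monodromy.

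Thus $H\supseteq p^aT$ for some $a$. For $r=a+1$, the group $H_r$ contains $p^aX[p^{a+1}]=X[p]$, so its tangent space at the identity has dimension at least $\dim X=d$.

On the other hand, $\xi_r\in H_r(L\otimes_KL)$ is a cocycle. By faithfully flat descent, it defines an $H_r$-torsor $\Spec K'$ over $K$ together with a point $\tau\colon K'\to L$. This point trivializes the torsor over $L$, and under the resulting isomorphism $L\otimes_KK'\cong L\otimes_kB_r$, the map
\[
1\otimes\tau\colon L\otimes_KK'\to L\otimes_KL
\]
becomes the injection of Proposition~\ref{prop:subgroup}. Hence $\tau$ is injective, and $K'$ is a finite field extension of $K$. In particular, $[K':K'^p]=[K:K^p]=p^m$. The cotangent space of $H_{r,L}$ at the identity is $\Omega^1_{K'/K}\otimes_{K',\tau}L$, and we conclude that
\[
d\le\dim_{K'}\Omega^1_{K'/K}\le\dim_{K'}\Omega^1_{K'/k}=m.\qedhere
\]
\end{proof}

\begin{remark}
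For an ordinary abelian variety, one may take $T=\Z_p(1)^d$, and the torsor above is obtained by extracting $p^r$-th roots of the $d$ Serre--Tate parameters. Full monodromy amounts to the multiplicative independence of these parameters over $\Z_p$, which can already occur over a curve. It is homogeneity that turns multiplicative independence into a bound on the dimension.
\end{remark}

\section{Hecke orbits on Shimura varieties}\label{sec:hecke}

We return to the data $(\sG,\sX,\sK)$ and $G=\sG^{\mathrm{ad}}$ of the introduction.

\subsection{Background on integral canonical models}

For almost all $p$, the group $\sK_p$ is hyperspecial and determines a reductive model of $G$ over $\Z_p$. The Shimura variety then has a smooth integral canonical model at each place of the reflex field above $p$, again for almost all $p$. Write $S_0$ for its special fiber, which is a variety over a finite field $\kappa$, and put $S=S_0\otimes_\kappa k$. The following statement gathers everything that we use about it.

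\begin{theorem}[\cite{BST,MY,KP,HKKP,Kis17}]\label{thm:input}
For all but finitely many $p$, the following hold.
\begin{enumerate}
\item The prime-to-$p$ tower reduces to a tower of finite \'etale covers of $S_0$, with an action of $\sG(\mathbb{A}_f^p)$. The connected components of $S$ correspond bijectively to those of the complex Shimura variety.
\item There is an $F$-crystal with $G$-structure $\cM$ on $S_0$, of the minuscule type given by the Hodge cocharacter $\mu$. In particular, the slopes of $\cM(\fg)$ lie in $[-1,1]$. The pullback of $\cM$ to the limit of the tower is isomorphic to each of its Hecke translates.
\item The vector bundle with connection underlying $\cM(\fg)$ has a filtration by subbundles, given by \eqref{eq:hodge} at geometric points. Its Kodaira--Spencer map is injective on every fiber of the tangent bundle of $S$.
\item For $\ell\neq p$, the lisse sheaf $\fg_\ell$ on $S_0$ attached to the tower and the adjoint representation is pure of weight zero.
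\item After pullback to a finite \'etale cover of $S_0$, the $F$-isocrystal $\cM(\fg)[1/p]$ is overconvergent. Moreover, at each closed point of this cover, the $\ell$-adic Frobenius and the linearized crystalline Frobenius define the same $\Q$-rational point of the variety $G/\!\!/G$ of semisimple conjugacy classes.
\end{enumerate}
\end{theorem}

Let us indicate where these facts are found. The models and their Hecke correspondences are constructed in \cite{BST} and \cite{MY}. For large $p$ they have smooth compactifications with relative normal crossings boundary, which accounts for the statement on components in (1).

Madapusi and Youcis show that the $p$-adic completion of the model has a formally \'etale map to the stack of apertures of \cite{GM}, whose \'etale realization is the canonical $p$-adic local system. The crystal $\cM$ is the crystalline realization of this aperture, pushed out to $G$. The local system is Hecke equivariant and the \'etale realization is fully faithful over normal flat bases \cite{MY}, whence (2). Statement (3) is the infinitesimal form of formal \'etaleness, by the Grothendieck--Messing theory of \cite{GM}.

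By Borel density and tame specialization, the geometric $\ell$-adic monodromy of each component of $S$ is Zariski dense in $G$. Each simple ideal of $\fg\otimes\overline{\Q}_\ell$ therefore gives an irreducible sheaf with trivial determinant, and (4) follows from \cite{Laf02,Del12}.

Finally, (5) can be checked separately for each $\Q$-simple factor of $G$. For factors of real rank at least two, it is the main theorem of \cite{KP} together with \cite[Theorem 1.1]{HKKP} and the remarks following it. There the isocrystal is identified with the one associated with the canonical $p$-adic local system, so it agrees with ours. A factor of real rank one is of type $A$. Its Shimura variety is covered, component by component, by Shimura varieties of Hodge type. On those, the isocrystal is a summand of a tensor construction on that of an abelian scheme, hence overconvergent, and the compatibility is due to Kisin~\cite{Kis17}.

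\medskip

From now on, $p$ is as in Theorem~\ref{thm:input}, and $\ell\neq p$ is such that $G_{\Q_\ell}$ has no anisotropic simple factor. Let $S_\infty\to S$ be the limit of the covers obtained by shrinking $\sK_\ell$. The group $\sG(\Q_\ell)$ acts on $S_\infty$, and $S_\infty\to S$ is a pro-\'etale Galois cover whose group is the quotient of $\sK_\ell$ by a central subgroup.

\begin{definition}
A subset of $S$ is \emph{Hecke stable} if its preimage in $S_\infty$ is stable under $\sG(\Q_\ell)$. The \emph{$\ell$-power Hecke orbit} of $x\in S(k)$ is the smallest Hecke stable subset containing $x$. For $b\in G(\Qb)$, the \emph{central leaf} $C_b$ is the set of all points of $S$, closed or not, at which $\cM$ is geometrically isomorphic to $\cM_b$.
\end{definition}

For any $F$-crystal with $G$-structure, such a locus is closed in its Newton stratum \cite[Section 2]{HK19}. We regard $C_b$ as a reduced locally closed subscheme of $S$. It is Hecke stable by Theorem~\ref{thm:input}(2). Since $S_\infty\to S$ is open, closures of Hecke stable subsets are Hecke stable.

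\subsection{The generic point of an orbit closure}

Let $x\in C_b(k)$, let $Z\subseteq C_b$ be the reduced closure of its $\ell$-power Hecke orbit, and let $Y$ be an irreducible component of $Z$. Choose a point $\eta\in S_\infty$ above the generic point of $Y$, and a separable closure $K$ of $k(\eta)$. Then $K$ is also a separable closure of $k(Y)$, and $\cM_K$ is of the kind considered in Section~\ref{sec:bounds}. Write $Z_\infty\subseteq S_\infty$ for the preimage of $Z$, and $D\subseteq\sG(\Q_\ell)$ for the stabilizer of $\eta$.

\begin{lemma}\label{lem:homogeneous}
The crystal $\cM_K$ is homogeneous.
\end{lemma}
\begin{proof}
Let $f\in K$ be fixed by all $\gamma$ with $\gamma^*\cM_K\cong\cM_K$. These include the elements of $\Gal(K/k(Y))$, so $f\in k(Y)$. By Theorem~\ref{thm:input}(2), they also include every extension to $K$ of the action of an element of $D$ on $k(\eta)$. Hence $f$ is fixed by $D$.

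We may thus transport $f$ to the residue field of each point in the $\sG(\Q_\ell)$-orbit of $\eta$. Assign the value $0$ to the remaining generic points of $Z_\infty$. The resulting family is invariant under $\sG(\Q_\ell)$. In particular, it is invariant under $\sK_\ell$, and by Galois theory it comes from a rational function $\tilde{f}$ on $Z$ extending $f$. Domains of definition are compatible with faithfully flat pullback, so that of $\tilde{f}$ is a Hecke stable dense open subset of $Z$. It meets the orbit of $x$, and hence contains it. By invariance, $\tilde{f}$ takes a single value on this orbit, which is dense in $Z$. So $f\in k$.
\end{proof}

The next proof adapts the arguments of Chai~\cite{Cha05} and van Hoften \cite[Section 3]{vH}.

\begin{proposition}\label{prop:monodromy}
The crystal $\cM_K$ has full monodromy.
\end{proposition}
\begin{proof}
The generic points of $Z_\infty$ are permuted by $\sG(\Q_\ell)$ and form finitely many $\sK_\ell$-orbits. Therefore $D$ is cocompact in $\sG(\Q_\ell)$. This has the following consequence:
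\begin{itemize}
\item[$(*)$] If $G_{\Q_\ell}$ acts on an affine variety, then every $\Q_\ell$-point $v$ fixed by $D$ is fixed by $G_{\Q_\ell}$.
\end{itemize}
Indeed, the $\sG(\Q_\ell)$-orbit of $v$ is compact. A homomorphism $\mathbb{G}_a\to G_{\Q_\ell}$ lifts to $\sG_{\Q_\ell}$, so its orbit map at $v$ is given by polynomials that are bounded on $\Q_\ell$, and these are constant. The images of such homomorphisms generate $G_{\Q_\ell}$, by our assumption on $\ell$.

Enlarge $\kappa$ so that $Y$ descends to a subvariety $Y_0\subseteq S_0$. Let $\eta_0$ be the image of $\eta$ in the tower over $\kappa$, and let $D_0\supseteq D$ be its stabilizer. The points above $\eta_0$ form one orbit under $\Gal(k/\kappa)$, whose action commutes with the Hecke action. They all have stabilizer $D$, so $D$ is normal in $D_0$. The images $\Pi\subseteq\Pi_0$ of $D\cap\sK_\ell$ and $D_0\cap\sK_\ell$ in $G(\Q_\ell)$ are the geometric and arithmetic monodromy of $\fg_\ell$ on the smooth locus of $Y_0$.

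Let $N$ be the identity component of the Zariski closure of $\Pi$. It is semisimple by Theorem~\ref{thm:input}(4) and \cite{Del80}. A Lie algebra has the same derived algebra as its algebraic hull, so $\fn=\Lie N$ is also the Lie algebra of $\Pi$. The group $D$ commensurates $D\cap\sK_\ell$, and hence normalizes $N$. The normalizer of $N$ is reductive, so the quotient of $G_{\Q_\ell}$ by it is affine. By $(*)$, the subgroup $N$ is normal in $G_{\Q_\ell}$.

For $\delta\in D$ and $g\in D_0\cap\sK_\ell$ close to $1$, the commutator $\delta g\delta^{-1}g^{-1}$ lies in $D\cap\sK_\ell$. Thus $D$ fixes the image of $\Lie\Pi_0$ in $\fg_{\Q_\ell}/\fn$ pointwise. By $(*)$ this image consists of $G$-invariants, so it is zero. Hence $\Pi_0$ has finite image in $G_{\Q_\ell}/N$.

Now pass to a connected component $Y'$ of the preimage of the smooth locus of $Y$ in the cover of Theorem~\ref{thm:input}(5), enlarging $\kappa$ again. This changes neither $N$ nor $K$. Let $G_1=\mathrm{Res}_{F/\Q}G_1'$ be a $\Q$-simple factor of $G$ that is not contained in $N$, with $G_1'$ absolutely simple. Then $\Pi_0$ acts through a finite group, say of order $n$, on at least one simple ideal of $\fg_1\otimes\overline{\Q}_\ell$. Since Frobenius classes are $\Q$-rational, the characteristic polynomials of a given Frobenius element on these simple ideals are the conjugates of one polynomial over $F$. So all Frobenius eigenvalues on $\fg_1$ are $n$-th roots of unity.

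We draw two conclusions. First, by the Chebotarev density theorem, the same holds for the eigenvalues of all elements of $N$ on $\fg_1$, so $N$ projects trivially to $G_1$. Hence $N$ is a product of $\Q$-simple factors of $G$, and we may regard it as a group over $\Q$. Second, by compatibility, $\cM(\fg/\fn)$ has only the slope $0$ on $Y'$. Hence $U\subseteq N_{\Qb}$.

Apply Theorem~\ref{thm:independence} to $\fg/\fn$ and to $\fg$. It shows that the overconvergent monodromy group of $\cM(\fg)$ on $Y'$ has finite image in $(G/N)_{\Qb}$ and has the same dimension as $N$. Its identity component is therefore $N_{\Qb}$. In particular, the isocrystal is semisimple, and the stabilizer of the slope filtration in this group has unipotent radical $U$. By Theorem~\ref{thm:parabolicity}, the monodromy group of $\cM_K(\fg)$ is $U$. Since $\fg$ is a faithful representation of $G$, the dimension formula of Definition~\ref{def:conditions}(2) follows for every $V$.
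\end{proof}

\subsection{Density in central leaves}

We can now put the two bounds together.

\begin{theorem}\label{thm:main}
Every non-empty central leaf $C_b$ is smooth of pure dimension $\langle2\rho,\nu_b\rangle$. Every locally closed Hecke stable subset of $C_b$ is a union of connected components. This applies in particular to the closure of any $\ell$-power Hecke orbit.
\end{theorem}
\begin{proof}
Put $d=d(b)$. Let $K$ be a separable closure of the function field of an irreducible component of $C_b$. Then $\Der_k(K)$ embeds in the tangent space of $S$ at the corresponding $K$-point, so $\cM_K$ is immersive by Theorem~\ref{thm:input}(3). The upper bound in Theorem~\ref{thm:bounds} gives $\dim C_b\le d$.

Let $Z$ be the closure in $C_b$ of the orbit of a point $x\in C_b(k)$. By Lemma~\ref{lem:homogeneous}, Proposition~\ref{prop:monodromy}, and the lower bound in Theorem~\ref{thm:bounds}, each irreducible component of $Z$ has dimension at least $d$. So $Z$ is a union of irreducible components of $C_b$, all of dimension $d$. As $x$ was arbitrary, $C_b$ has pure dimension $d$, and each of its closed Hecke stable subsets is a union of irreducible components.

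Consequently, a closed Hecke stable subset that is nowhere dense in $C_b$ is empty. This applies to the singular locus, which is Hecke stable because Hecke correspondences are \'etale. Thus $C_b$ is smooth, and its irreducible components are its connected components. It also applies to the complement of a locally closed Hecke stable subset in its closure, which completes the proof.
\end{proof}

\begin{remark}
One may define finer leaves by using the cuspidal quotient $\sG^c$ as structure group, as in \cite{MY}, in place of $G=\sG^{\mathrm{ad}}$. Each of these is a locally closed Hecke stable subset of one of our leaves, and hence a union of its components. So Theorem A holds with either convention.
\end{remark}

\begin{corollary}\label{cor:ordinary}
The prime-to-$p$ Hecke orbit of a $\mu$-ordinary point $x\in S(k)$ is Zariski dense in $S$.
\end{corollary}
\begin{proof}
The Newton cocharacter $\nu_x$ is the Galois average of the Hodge cocharacter, so $\langle2\rho,\nu_x\rangle=\langle2\rho,\mu\rangle=\dim S$. By Theorem~\ref{thm:main}, the closure of the prime-to-$p$ orbit is a non-empty union of connected components of $S$, and it is stable under all prime-to-$p$ Hecke correspondences. Since $\sK_p$ is hyperspecial, $\sG(\mathbb{A}_f^p)$ acts transitively on the geometric components of the prime-to-$p$ tower in characteristic zero \cite[Lemma 2.2.5]{Kis10}. By Theorem~\ref{thm:input}(1), the closure is all of $S$.
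\end{proof}

\end{document}
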